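\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathtt{i}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\uV}{\underline V}
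\newcommand{\uD}{\underline\Delta}

\title{Selection of the Turing wavelength by the noise\\ in two interacting Ising lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Beyond a Turing threshold, a long ring carries a whole band of stable periodic patterns. Without detailed balance there is no Gibbs weight to choose among them. For two Kac--Ising lines with an activator--inhibitor coupling, at fixed parameters near the threshold, we prove that the microscopic noise makes the choice. In the Kac limit followed by the thermodynamic limit, the stationary measure converges to a uniform translate of a single pattern. Its wave number is determined by the equality of the large deviation costs of adding and of removing one stripe.
\end{abstract}

\section{Introduction}

Capanna and Soprano-Loto \cite{CSL17a,CSL17b} proposed a particle system for the mechanism of Turing \cite{Tur52}. Two lines of Ising spins evolve by Glauber dynamics, with ferromagnetic Kac potentials of different ranges. The first line tends to agree with the second, and the second to disagree with the first. They derived the hydrodynamic equations and found a Turing instability. On a unit torus with one unstable pair of modes, they showed that the initial fluctuations grow into a sinusoid with uniform phase. Their analysis ends shortly before the growth saturates.

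We consider this system on a ring of arbitrary length $L$, with one change: the two lines interact through a Kac potential instead of site by site. The hydrodynamic equations are
\begin{equation}\label{hydro}
\begin{aligned}
\partial_tu_1&=-u_1+\tanh\big(\beta_1\,\phi_1*u_1+\beta_1\lambda\,\phi_1*u_2\big),\\
\partial_tu_2&=-u_2+\tanh\big(\beta_2\,\phi_2*u_2-\beta_2\lambda\,\phi_1*u_1\big).
\end{aligned}
\end{equation}
Beyond the threshold, the number of their stable periodic solutions is proportional to $L$, and the wave numbers fill the Eckhaus band \cite{Eck65}. The spins move between these patterns by rare events. Our purpose is
\begin{enumerate}
\item to show that the costs of adding and of removing a stripe have limits as $L\to\infty$, which cross exactly once in the central part of the band;
\item to show that the stationary measure concentrates on the pattern at the crossing, to the exclusion of every other state.
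\end{enumerate}
These are Theorems \ref{costs} and \ref{main}. In both, the parameters stay fixed while $L\to\infty$.

Wavelength selection is an old problem in pattern formation \cite{CH93}. For reversible dynamics the free energy decides; the transitions were described by Langer and Ambegaokar \cite{LA67}, and are analysed rigorously for a ring of oscillators in \cite{BMS24}. That noise should select one wavelength also without detailed balance was proposed by Kerszberg \cite{Ker83} and Kurtze \cite{Kur96}. The proposal is supported by simulations of the stabilized Kuramoto--Sivashinsky equation \cite{OKS10,SK19}. The comparison of the two minimal actions was carried out numerically by Qiao, Zheng and Cross \cite{QZC16}. On the rigorous side, Freidlin--Wentzell theory \cite{FW12}, extended to a reaction--diffusion particle system in \cite{FLT19}, reduces the problem at fixed $L$ to variational problems that have no explicit solution. We know of no earlier proof of selection, in the thermodynamic limit, for a non-reversible system.

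The result has limits. It holds near the threshold, and the Kac limit is taken before $L\to\infty$. We prove that the selected wave number is unique, but not that it differs from the fastest growing one. Finally, we use that \eqref{hydro} has a Lyapunov function, as do other skew-gradient systems \cite{Yan02,CJM15}. For this reason the on-site coupling of \cite{CSL17b} and the equation of \cite{OKS10} are not covered.

The proofs start from the Ginzburg--Landau approximation, with mode filters as in \cite{Sch94}. We arrange it to be exact on the periodic patterns, so that its errors do not grow with $L$. The energy--momentum curve of dark solitons \cite{BGS08} then gives the two costs to leading order. Uniqueness at fixed parameters needs more. We show that nearly optimal transitions spend only a logarithmic time near the saddle. Stretching them proves that the costs are semiconcave, and hence monotone. Transplanting them between rings proves that the costs converge.

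\section{Definition and statement of the results}

Let $\mathbb T_L=\R/L\Z$ and $\Lambda_\gamma=\gamma\Z/L\Z$, with $L/\gamma\in\mathbb N$. A configuration assigns a pair $\sigma(x)\in\{-1,1\}^2$ to each $x\in\Lambda_\gamma$. Its magnetization is the measure $u_\gamma=\gamma\sum_x\sigma(x)\delta_x$. We write $\phi_i$ for convolution with the centered Gaussian density of variance $\tau_i$, so that $\hat\phi_i(k)=e^{-\tau_ik^2/2}$. The field produced by $u$ is
\[
h=\sK u,\qquad \sK=\begin{pmatrix}\beta_1\phi_1&\beta_1\lambda\phi_1\\-\beta_2\lambda\phi_1&\beta_2\phi_2\end{pmatrix}.
\]
With $h=\sK u_\gamma$, the spin $\sigma_i(x)$ flips at rate $e^{-\sigma_i(x)h_i(x)}/(2\cosh h_i(x))$. The process is irreducible. It is not reversible, because the cross couplings have opposite signs. We denote by $\pi_{L,\gamma}$ the stationary law of $u_\gamma$.

Equation \eqref{hydro} reads $\partial_tu=\cN(u)$, where $\cN(u)=-u+\tanh(\sK u)$; scalar functions act componentwise. Throughout, $\beta_2,\lambda,\tau_1,\tau_2$ are fixed and satisfy
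\begin{equation}\label{hyp}
0<\beta_2<1,\qquad 0<\lambda\le\frac{1-\beta_2}4,\qquad \varrho^2\tau_2\ge\tau_1,\quad\text{where }\varrho=\frac{\lambda\beta_2}{1-\beta_2}.
\end{equation}
The last condition asks that the inhibitor have a much longer range than the activator.

\subsection{Turing instability and the band of stable patterns}

The linearization at zero is $\sA=\sK-1$, with symbol $\sA(k)$. The first statement is of a classical kind and fixes the notation.

\begin{theorem}\label{band}\
\begin{enumerate}
\item[(i)] There are $\beta_c\in(1,2-\beta_2)$ and $k_c>0$ such that, at $\beta_1=\beta_c$, all eigenvalues of the matrices $\sA(k)$ have negative real part, except for a simple zero at $k=\pm k_c$. There are $b,\alpha>0$ such that, for $\beta_1=\beta_c+b\eps^2$, this eigenvalue continues smoothly to
\[
\mu(k)=\alpha\big(\eps^2-(k-k_c)^2\big)+O(\eps^3+|k-k_c|^3).
\]
\item[(ii)] For small $\eps$ and $k=k_c+\eps q$, $|q|\le0.9$, equation \eqref{hydro} has a steady solution of period $2\pi/k$,
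\[
U_k(x)=2\eps\sqrt{1-q^2}\,\cos(kx)\,\be+O(\eps^2),
\]
depending smoothly on $k$. Here $\be\in\R^2$ is a fixed nonzero vector.
\item[(iii)] Define $q_n$ by $2\pi n/L=k_c+\eps q_n$, and let $\cK_n$ be the circle of translates of $U_{2\pi n/L}$. Fix $q_1<1/\sqrt3$. If $\eps$ is small and $\eps L$ is large, every $\cK_n$ with $|q_n|\le q_1$ attracts all initial data that are uniformly close enough to it.
\end{enumerate}
\end{theorem}

From now on $\beta_1=\beta_c+b\eps^2$. The translates of the $U_k$ are called \emph{rolls}.

\subsection{Selection at the microscopic level: the stationary measure}

Let $\mathcal X$ be the set of measurable $u:\mathbb T_L\to[-1,1]^2$, with the weak topology. A path in $\mathcal X$ has \emph{control} $f=\partial_tu-\cN(u)$ and \emph{action} $I=\iint\sum_i\cL(u_i,h_i,f_i)\,dx\,dt$, where
\[
\cL(u,h,f)=\sup_{p\in\R}\{pf-\mathcal H\},\qquad
\mathcal H=\sum_{s=\pm1}\frac{(1+su)(1-s\tanh h)}4\big(e^{-2sp}-1+2sp\big).
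\]
This is the large deviation rate of the spin system, at speed $\gamma^{-1}$. We always have $\cL\ge c\min(f^2,|f|)$. For $|u|<1$, the function $\cL/f^2$ is smooth, even in $(u,h,f)$, and equal to $1/4$ at the origin.

A path is \emph{regular} if $f$ is bounded and $|u_i|$ is bounded away from $1$ on $\{f_i\neq0\}$. Let $V_L(n,n')$ be the infimum of the action over regular paths, of any finite duration, from $\cK_n$ to $\cK_{n'}$.

\begin{theorem}\label{costs}
There are $q_0,\nu>0$ such that the following holds for each small enough $\eps$. There exist functions $v_\pm$ on $[-q_0,q_0]$, depending on $\eps$, with
\[
\lim_{L\to\infty}\ \max_{n:\,|q_n|\le q_0}\big|V_L(n,n\pm1)-\nu\eps^3v_\pm(q_n)\big|=0 .
\]
All difference quotients of $v_+$ and of $-v_-$ lie in $[2,4]$. Moreover, $v_\pm(0)\to2\sqrt2/3$ as $\eps\to0$.
\end{theorem}

Hence there is exactly one $q_*$ with $v_+(q_*)=v_-(q_*)$. We put $k_*=k_c+\eps q_*$; note that $k_*=k_c+o(\eps)$. The next theorem is the main result.

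\begin{theorem}\label{main}
Fix $\eps>0$ small enough. There are numbers $r_L$, tending to $0$ as $L\to\infty$, with the following property. For all large $L$, every limit point of $\pi_{L,\gamma}$ as $\gamma\to0$ is carried by the circles $\cK_n$ with $|2\pi n/L-k_*|\le r_L$.
\end{theorem}

\begin{corollary}\label{cor}
Start the process from any configuration, and let $g\in C_c(\R,\R^2)$. As $t\to\infty$, then $\gamma\to0$ along any convergent subsequence, and then $L\to\infty$,
\[
\gamma\sum_xg(x)\cdot\sigma(t,x)\ \longrightarrow\ \int g(x)\cdot U_{k_*}(x+\zeta)\,dx
\]
in distribution, where $\zeta$ is uniform on $[0,2\pi/k_*)$.
\end{corollary}

\section{Proofs}

Constants may depend on the parameters in \eqref{hyp} and on numbers fixed beforehand, such as $q_1$, $M$ and $\kappa$ below. Unless we say otherwise, they do not depend on $\eps$, $L$ or $\gamma$. We put $\ell=\eps L$. The symbol $o(1)$ refers to the limit $(\eps,1/\ell)\to0$, \emph{with no relation between $\eps$ and $\ell$}, and is uniform in the other variables. We write $\eps^{a-}$ for $\eps^a$ times a power of $\log(1/\eps)$. Items (i) and (ii) of Theorem \ref{band} are used freely; their proof, in Subsection \ref{sband}, is independent of the rest.

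\subsection{Notation and auxiliary results}

The lemmas of this subsection are proved in the Appendix.

\subsubsection*{Steady states}

Let $\sQ=\mathrm{diag}(1/\beta_1,-1/\beta_2)$. The operator $\sQ\sK$ is symmetric, so the functional
\[
\Phi(u)=\frac12\int u\cdot\sQ\sK u-\int\sum_i\sQ_{ii}\log\cosh h_i
\]
has gradient $-\sQ\sK\cN(u)$. Put $\cE_0=\Phi+(1-\beta_2)^{-1}\int\cN_2^2$.

\begin{lemma}\label{lyap}
Along every path of finite action,
\[
\frac{d\cE_0}{dt}\le-\frac14\int\big(\cN_1\,\phi_1\cN_1+\cN_2^2\big)+C\,\frac{dI}{dt}.
\]
All steady states satisfy $|u|\le C\eps$. They form finitely many connected components $\cK_i$. On each of them $\Phi$ has a constant value $\Phi_i$, and any two points are joined by regular paths of arbitrarily small action.
\end{lemma}

The integral in the lemma is weakly lower semicontinuous and vanishes only at steady states. Hence a \emph{connection}, by which we mean a path of finite action defined for all $t\in\R$, approaches a component at each end.

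Let $V(i,j)$ be the infimum of the action over regular paths from $\cK_i$ to $\cK_j$. Let $\uV(i,j)$ be the infimum of the total action over finite chains of connections. Both satisfy the triangle inequality, and $\uV\le V$. We call $\cK_i$ \emph{stable} if $V(i,j)>0$ for all $j\ne i$. By Lemma \ref{lyap}, $V(i,j)=0$ with $j\neq i$ forces $\Phi_j<\Phi_i$. So every component leads to a stable one at zero cost. The index $n$ is reserved for the circles of rolls.

\subsubsection*{Amplitude variables}

Let $\be(k)$ be an eigenvector for $\mu(k)$, and let $\be^*(k)=\sQ\be(k)/(\be(k)\cdot\sQ\be(k))$ be the dual one. Without an argument, they denote the values at the threshold, normalized by $\be^*\cdot\be^3=\alpha$. In the variables $X=\eps x$, $T=\alpha\eps^2t$, $u=\eps z$, $f=\alpha\eps^3F$, a path satisfies
\[
z_T=N(z)+F,\qquad N(z)=\frac{\sA z}{\alpha\eps^2}-\cC(\sK z),\qquad \cC(H)=\frac{\eps H-\tanh\eps H}{\alpha\eps^3}=\frac{H^3}{3\alpha}+O(\eps^2H^5).
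\]
We use the norm $\|z\|^2=\frac12|\be^*|^2\int_0^\ell|z|^2dX$ for $\R^2$-valued fields. For scalar functions we use the usual $L^2$ norm and the real inner product.

From now on actions are measured in units of $\nu\eps^3$, where $\nu=2\alpha/|\be^*|^2$. The functionals $\Phi$ and $\cE_0$ are multiplied by $c_0/(\nu\eps^3)$, where $c_0^{-1}=|\be^*|^2\,\be\cdot\sQ\be$. Then $\nabla\Phi=-c_0\sQ\sK N$ and $|\cE_0-\Phi|\le C\eps^2\|N\|^2$. Lemma \ref{lyap} gives a constant $c_*\in(0,1]$ with
\begin{equation}\label{crude}
\uV(i,j)\ge c_*(\Phi_j-\Phi_i).
\end{equation}

As shown in Subsection \ref{sband}, the rolls have the form
\begin{equation}\label{rolls}
\eps^{-1}U_k(x)=2\rho(q)\,\be(k)\cos(kx)+\eps^2Z_q(kx),\qquad k=k_c+\eps q .
\end{equation}
Here $\rho(q)-\sqrt{1-q^2}=O(\eps)$ and $Z_q=O(1)$, with all derivatives, and $\be^*(k)$ annihilates the first harmonic of $Z_q$. Choose $m(q)=1+O(\eps)$, again with all derivatives, equal to $\rho(q)/\sqrt{1-q^2}$ for $|q|\le0.8$.

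Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\delta=1/\log(1/\eps)$, $\chi(k)=\chi_0((k-k_c)/\delta)$ and $\tilde\chi(k)=\chi_0((k-k_c)/2\delta)$. With $D=-\ii\partial_x$, define
\[
\sB z=e^{-\ii k_cx}\,(\chi m^{-1}\be^*)(D)\cdot z,\qquad \sJ\psi=2\,\mathrm{Re}\,(\tilde\chi m\be)(D)\big(e^{\ii k_cx}\psi\big),\qquad \Pi=\sJ\sB .
\]
We call $\psi=\sB z$ the \emph{envelope} of $z$. Multipliers act on envelopes through $k=k_c+\eps q$, so that $\sB\sJ=\chi$. The semigroup $e^{t\sA}(1-\Pi)$ is bounded by $\delta^{-C}e^{-c\delta^2t}$, on $L^2$ and on $L^\infty$.

The factor $m$ makes the envelopes of the rolls exactly equal to the \emph{plane waves} $\sqrt{1-p^2}\,e^{\ii(pX+\varphi)}$, $|p|\le0.8$. These are critical points of
\[
E(\psi)=\int\tfrac12|\psi_X|^2+\tfrac14(1-|\psi|^2)^2 .
\]
In the other direction, let $\psi^\flat=\chi_0(-\ii\partial_X)\psi$ and
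\[
\cU\psi=\sJ\psi+\eps^2(1-\Pi)\,\mathcal R\big(e^{\ii k_cx}\psi^\flat,\,e^{\ii k_cx}\psi^\flat_X\big).
\]
Here $\mathcal R\in C_c^\infty(\mathbb C^2,\R^2)$, bounded uniformly in $\eps$ with all derivatives, takes the value $Z_p(\varphi)$ at the point $\sqrt{1-p^2}\,e^{\ii\varphi}(1,\ii p)$ for $|p|\le0.8$. Thus $\cU$ maps plane waves exactly to rolls.

Extend all functions from the ring to $\R$, and put $\|g\|_Y=\|(1+(X-Y)^2)^{-2}g\|_{L^2(\R)}$ and $\|g\|_{j,Y}=\sum_{i\le j}\|\partial_X^ig\|_Y$. The norm of $H^j_{\rm ul}$ is $\sup_Y\|g\|_{j,Y}$. All errors will be measured by
\[
\cD(\psi)^2=\int_0^\ell\ \inf_{\psi'\text{ plane wave}}\|\psi-\psi'\|_{2,Y}^2\,dY .
\]
A field $z$ is \emph{moderate} if $|z|\le C$, its envelope is bounded in $H^1_{\rm ul}$, and $\|\sK(1-\Pi)z\|_\infty=o(1)$.

\begin{lemma}\label{red}
Let $\psi,\psi'$ be bounded in $H^1_{\rm ul}$, and let $\|\sK v\|_\infty+\|\sK v'\|_\infty=o(1)$. Then
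\begin{gather}
\big\|\sB\big[\cC(\sK(\sJ\psi+v))-\cC(\sK(\sJ\psi'+v'))\big]-|\psi|^2\psi+|\psi'|^2\psi'\big\|_Y\le o(1)\|\psi-\psi'\|_{1,Y}+C\|v-v'\|_Y,\label{cubic}\\
\|N(\cU\psi)\|\le C\cD(\psi),\qquad \|\sB N(\cU\psi)+\chi\nabla E(\psi)\|+\|\sB\cU\psi-\psi\|_{H^1}\le o(1)\cD(\psi).\label{lift}
\end{gather}
If $z$ is moderate and $\psi=\sB z$, then
\begin{equation}\label{slave}
\|z-\cU\psi\|\le\eps^{2-}\big(\cD(\psi)+\|N(z)\|\big),\qquad\|\sB N(z)+\nabla E(\psi)\|\le o(1)\big(\cD(\psi)+\|N(z)\|\big).
\end{equation}
For every field $g$ and every envelope $w$,
\begin{equation}\label{pair}
c_0\langle\sQ\sK g,\sJ w\rangle=\langle\sB g,w\rangle+o(1)\|g\|\,\|w\|_{H^1}.
\end{equation}
\end{lemma}

Fix $M=4/c_*+2$. A connection is \emph{tame} if its action is at most $M$ and $|f|\le C\eps^{5/4}$.

\begin{lemma}\label{tame}
A connection of action at most $M$ can be replaced by a tame one, with the same ends and no larger action. Along a tame connection, all fields are moderate, $dI/dT=(\frac14+o(1))\|F\|^2$, and the end components are approached in $L^2$. In particular, $V=\uV$ whenever $\uV<M$.
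\end{lemma}

\subsubsection*{The landscape around a roll}

Fix $q_1<1/\sqrt3$ and a circle $\cK_n$ with $|q_n|\le q_1$. Write $q=q_n$, $r=\sqrt{1-q^2}$ and $\psi=e^{\ii qX}a$. We subtract from $E$ its value at $a\equiv r$. Then
\[
E=G+qP,\qquad G=\int\tfrac12|a_X|^2+\tfrac14(r^2-|a|^2)^2,\qquad P=\int\mathrm{Im}(\bar aa_X).
\]
These quantities depend on $n$. When $G$ is bounded, replacing $n$ by $n+j$ lowers $P$ by $2\pi j(r^2+o(1))$.

Let $\Delta_0=2\sqrt2/3$. Let $\mathcal G$ be the $2\pi r^2$-periodic function given by
\[
\mathcal G\big(r^2(2\vartheta-\sin2\vartheta)\big)=\Delta_0r^3\sin^3\vartheta,\qquad 0\le\vartheta\le\pi .
\]
It is even, and strictly concave on $(0,2\pi r^2)$, with slope $r\cos\vartheta/\sqrt2$. Since $2q^2<r^2$, the function $\mathcal G(p)+qp$ has a maximum point $p_+$ in this interval. Put
\[
p_-=p_+-2\pi r^2,\qquad\Delta_\pm(q)=\mathcal G(p_\pm)+qp_\pm,\qquad\uD=\min(\Delta_+,\Delta_-).
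\]
The $\Delta_\pm$ are the barriers of \cite{LA67}. They are smooth, with $\Delta_\pm(0)=\Delta_0$, $\Delta_\pm'(0)=\pm\pi$ and $\Delta_+-\Delta_-=2\pi qr^2$. The function $\uD$ is even, with values in $(0,1)$. For $c>0$ we define the \emph{well}
\[
\cW_n(c)=\{\psi:\ p_-<P<p_+,\ E<\uD(q)-c\}.
\]
We call $\psi$ \emph{flat} if $\||a|-r\|_\infty+\|a_X\|_\infty$ is below a small constant depending on $q_1$.

\begin{lemma}\label{GL}\
\begin{enumerate}
\item[(a)] $G\ge\mathcal G(P)-o(1)$. Hence $E=\uD-c$ on the boundary of $\cW_n(c)$.
\item[(b)] If $G$ is bounded, $\cD\le C(1+\|\nabla E\|)$. If $\psi$ is flat or belongs to $\cW_n(c)$, then $\cD\le C\|\nabla E\|$.
\item[(c)] Consider a sequence with $q\to0$, $\ell\to\infty$ and $\limsup G\le\Delta_0$. If $P\to\pi$ modulo $2\pi$, then, up to translations and rotations, $a\to\tanh(X/\sqrt2)$ in $H^1_{\rm loc}$, and no part of $G$ escapes to infinity.
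\item[(d)] If along such a sequence $\|\nabla E\|\to0$ and $P$ stays away from $\pi+2\pi\Z$, then eventually $\psi$ is flat and $\mathrm{dist}(P,2\pi\Z)\le2$.
\end{enumerate}
\end{lemma}

The next lemma takes the place of detailed balance.

\begin{lemma}\label{sharp}
For every $\kappa>0$ there is a functional $\cE=\Phi+O(\eps^2\|N\|^2)$ such that, along tame connections,
\[
\frac{d\cE}{dT}\le(1+\kappa)\frac{dI}{dT}-c\|N\|^2 .
\]
If $z$ is moderate and its envelope has $G+|P|\le C$, then $\cE(z)\ge\Phi_n+E(\sB z)-o(1)$.
\end{lemma}

We note some consequences. Applying the last inequality to two neighbouring rolls, in both orders, gives
\begin{equation}\label{step}
\Phi_{n+1}-\Phi_n=2\pi q_n(1-q_n^2)+o(1).
\end{equation}
By \eqref{slave}, Lemma \ref{GL}(b) remains true for moderate fields with $\|N\|$ in place of $\|\nabla E\|$. So the only steady states with envelope in $\cW_n(c)$ are those of $\cK_n$, and $\cK_n$ is a component. Furthermore,
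\begin{equation}\label{cross}
\cE\ge\Phi_n+\uD(q_n)-c-o(1)\quad\text{when a tame connection crosses the boundary of }\cW_n(c).
\end{equation}
Since $c$ and $\kappa$ are arbitrary, every other component $\cK_i$ satisfies
\begin{equation}\label{barrier}
\uV(n,i)\ge\uD(q_n)-o(1),\qquad \uV(i,n)\ge\min\{M,\ \Phi_n-\Phi_i+\uD(q_n)\}-o(1).
\end{equation}
In particular, $\cK_n$ is stable.

\begin{lemma}\label{trial}
There is $c_1=c_1(q_1)>0$ with the following property. Choose a sign with $\Delta_\pm\le\uD+c_1$. Then there is a tame connection leaving $\cK_n$, of action at most $\Delta_\pm+o(1)$, whose control vanishes after it reaches a field $z^\circ$ with
\[
\cE(z^\circ)=\Phi_n+E(\sB z^\circ)+o(1),\qquad E(\sB z^\circ)\le\Delta_\pm-2c_1 .
\]
The momentum $P(\sB z^\circ)$ lies in the interval $\pm2\pi r^2+(p_-,p_+)$, at distance at least $c$ from its ends.
\end{lemma}

Let $\fe(q)=-(1-q^2)^2/4$.

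\begin{lemma}\label{stable}\
\begin{enumerate}
\item[(a)] For each state in a stable component there is $q\in[-1/\sqrt3,1/\sqrt3]$ such that
\[
\|\psi_X-\ii q\psi\|_\infty+\||\psi|^2-1+q^2\|_\infty=o(1),\qquad\Phi=\ell\,(\fe(q)+o(1)).
\]
If $|q|\le q_1$, the state is a roll.
\item[(b)] For every $\eta>0$ there is $q_2\in(1/2,1/\sqrt3)$ with the following property. Each stable $\cK_j$ with $\Phi_j>\ell\fe(q_2)$ satisfies $V(j,i)\le\eta\ell$ for some stable $\cK_i$ with $\Phi_i\le\ell\fe(q_2)$.
\end{enumerate}
\end{lemma}

The particle system enters only through the following form of the Freidlin--Wentzell theorem.

\begin{lemma}\label{FW}
Fix $L$. Along a subsequence of any sequence $\gamma\to0$, there are numbers $W_i\in[0,\infty]$, indexed by the stable components, with two properties. Every limit of $\pi_{L,\gamma}$ is carried by the stable components with $W_i=0$. For every nonempty proper set $\mathcal I$ of stable components,
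\begin{equation}\label{balance}
\min_{i\in\mathcal I,\,j\notin\mathcal I}\big(W_i+\uV(i,j)\big)\le\min_{i\in\mathcal I,\,j\notin\mathcal I}\big(W_j+V(j,i)\big),
\end{equation}
where $j$ also ranges over stable components.
\end{lemma}

Finally, for a phase $\theta$ with $\|\theta_X\|_\infty\le1/10$ and $\|\theta_X\|_{H^2}\le C$, put
\[
\psi[\theta]=\sqrt{1-(q+\theta_X)^2}\,e^{\ii(qX+\theta)}.
\]
Comparison with the tangent plane wave at each $Y$ gives $\cD(\psi[\theta])\le C\|\theta_{XX}\|_{H^1}$. So the heat flow $\theta_s=e^{s\partial_X^2}\theta$ joins $\psi[\theta]$ to a plane wave, with
\begin{equation}\label{heat}
\int_0^\infty\Big(\cD(\psi[\theta_s])^2+\|\partial_s\psi[\theta_s]\|_{H^1}^2\Big)ds\le C\|\theta_X\|_{H^2}^2 .
\end{equation}

\subsection{Proof of Theorem \ref{costs}}

We use the lemmas with $q_1=1/2$. We choose small numbers $w_0\gg\eta_1\gg\eta_2\gg q_0$, in this order, and consider $|q_n|\le2q_0$. The letter $\varsigma$ denotes quantities that can be made smaller than any function of $w_0$ and $\eta_1$, by taking $\eta_2,q_0,\eps,1/\ell$ small.

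\subsubsection*{Step 1: the costs to leading order}

For small $q_0$, Lemma \ref{trial} applies with both signs, and $\sB z^\circ\in\cW_{n\pm1}(c_1/2)$. By \eqref{step} and \eqref{cross}, the free evolution of $z^\circ$ stays in this well, so it converges to $\cK_{n\pm1}$. The lower bounds are in \eqref{barrier}. Using \eqref{step} again, we get
\begin{equation}\label{lead}
V(n,n\pm1)=\Delta_\pm(q_n)+o(1)\le\Delta_0+7q_0 .
\end{equation}

\subsubsection*{Step 2: cheap transitions change the number of stripes by one}

We prove that
\begin{equation}\label{only}
\uV(n,j)>\Delta_0+8q_0\quad\text{for every stable }\cK_j\text{ other than }\cK_n,\cK_{n\pm1}.
\end{equation}
Take a tame connection from $\cK_n$ to another stable component, of action at most $\Delta_0+9q_0$. By Lemma \ref{sharp} and continuity, as long as $|P|\le10$ we have
\begin{equation}\label{apriori}
G\le\Delta_0+Cq_0,\qquad\int_{-\infty}^T\|N\|^2\le C .
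\end{equation}
Let $T_1$ be the first time at which $|P|=\pi-\eta_2$. We treat the case $P(T_1)>0$; the other is the same. Let $T_2$ be the first later time at which $|P-\pi|=\eta_1$. Both times are finite. Indeed, by Lemma \ref{stable}(a), a stable state with bounded $G$ and $P$ is a roll, and its momentum is close to $2\pi\Z$.

Before $T_1$, Lemma \ref{GL}(b),(d) gives $\cD\le C\|N\|$. At time $T_1$ we have $E\ge\Delta_0-\varsigma$. By Lemma \ref{sharp}, the action after $T_1$ is therefore at most $\varsigma$. By \eqref{slave},
\begin{equation}\label{GLineq}
\psi_T=-\nabla E+R,\qquad\|R\|\le2\|F\|+o(1)(\cD+\|N\|),\qquad\frac{dE}{dT}\le-\frac12\|\nabla E\|^2+\frac12\|R\|^2 .
\end{equation}
After $T_1$, and while $|P|\le10$, the integral of $\|R\|^2$ over a unit interval is at most $\varsigma$. The same bound holds over a whole stay in a well, because there $\cD\le C\|N\|$.

There is $c_2=c_2(\eta_1)>0$ such that $E\le\Delta_0-c_2$ at some time in $[T_2,T_2+1]$. Otherwise $\int(\|\nabla E\|^2+\|\psi_T\|^2)\le C(c_2+\varsigma)$ on this interval. Since $|dP/dT|\le C\|\psi_T\|$, the value of $|P-\pi|$ would stay close to $\eta_1$, while $\|\nabla E\|$ would be small at some time. This contradicts Lemma \ref{GL}(d).

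At the first such time, $\psi$ belongs to $\cW_n(c_2/2)$ or $\cW_{n+1}(c_2/2)$. By \eqref{GLineq}, it stays forever in the corresponding well with parameter $c_2/4$. So the connection ends in $\cK_{n+1}$. This proves \eqref{only}, and also
\begin{equation}\label{linger}
\int_\R\fd\,dT\le C(1+T_2-T_1),\qquad\text{where }\fd=\|F\|^2+\|N\|^2+\cD^2 .
\end{equation}

\subsubsection*{Step 3: leaving the saddle in logarithmic time}

We claim that, for each small $\eta>0$, there is a tame connection from $\cK_n$ to $\cK_{n\pm1}$ with
\begin{equation}\label{good}
I\le V(n,n\pm1)+C\eta,\qquad\int_\R\fd\,dT\le C\log(1/\eta).
\end{equation}
It also satisfies \eqref{apriori}, has $|P|<\pi$ for $T\le0$, and stays in a well of $\cK_{n\pm1}$ for $T\ge C\log(1/\eta)$.

Take the sign $+$, and a tame connection that is optimal up to $\eta$. Shift time so that $T_1=0$. If $T_2\le C\log(1/\eta)$, Step 2 proves the claim. Otherwise we modify the path.

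For integers $0\le j\le T_2$, let $\mathsf H_j=-\nabla^2E(\psi(j))$. At $S=\tanh(X/\sqrt2)$, this operator is $\partial^2+1-3S^2\le0$ on real functions and $\partial^2+1-S^2$ on imaginary ones. Its only positive spectrum is the simple eigenvalue $1/2$, with eigenfunction $\ii\,\mathrm{sech}(X/\sqrt2)$. In general, $\mathsf H_j\le\partial^2+1-|\psi(j)|^2$. By Lemma \ref{GL}(c) and localization with a slowly varying partition of unity, $\mathsf H_j$ has one eigenvalue close to $1/2$, and the rest of its spectrum is below $1/10$. Let $\xi_j$ be the normalized eigenfunction.

On $[0,T_2]$ we have $|E-\Delta_0|\le C\eta_1^2$. By \eqref{GLineq} and interpolation, $\psi$ varies by at most $C\sqrt{\eta_1}$ in the uniform norm over a unit time. So consecutive operators $\mathsf H_j$ are close, and we choose the signs so that consecutive $\xi_j$ are close.

Near the origin we can write $f=\Xi(u,h,g)$, where $g$ has the sign of $f$ and $\cL=g^2/4$. The function $\Xi/g$ is smooth and even. Let $z'$ agree with $z$ up to time $0$, and afterwards let it be driven by
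\[
g'=g\pm\alpha\eps^3\eta\,\mathbf 1_{[0,1]}(T)\,\sJ\xi_0 .
\]
This raises the action by at most $C\eta$, and $z'$ is moderate by Lemma \ref{tame}. Put $y=z'-z$ and $w=\sB y$. We have $|g|\le C\eps^{5/4}$, and the gradient of $\Xi/g$ is $O(\eps)$. So, apart from the added term, $\|F'-F\|\le C\eps^{1/4}(\|y\|+\eta)$. Duhamel's formula gives $\|(1-\Pi)y(T)\|\le\eps^{2-}(\eta+\sup_{T'\le T}\|y(T')\|)$. Hence, by \eqref{cubic},
\begin{gather*}
w_T=-\nabla^2E(\psi)\,w\pm\eta\mathbf 1_{[0,1]}\xi_0+R',\\
\|R'\|\le\big(o(1)+C\|w\|_{H^1}\big)\|w\|_{H^2}+o(1)\Big(\eta+\sup_{T'\le T}\|w(T')\|\Big).
\end{gather*}

We measure $w(j)$ in the norm $\langle w,(1-\mathsf H_j)w\rangle^{1/2}$, which is equivalent to that of $H^1$. As long as $\|w\|_{H^1}\le Cw_0$, the parabolic energy estimate gives
\[
w(1)=\pm c\,\eta\,\xi_0+O(\omega\eta),\qquad w(j+1)=e^{\mathsf H_j}w(j)+O\Big(\omega\max_{i\le j}\|w(i)\|_{H^1}\Big),
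\]
where $\omega$ is as small as we wish if $w_0$ and $\eta_1$ are small. Note that $e^{1/2}\in(1.6,1.7)$ and $e^{1/10}<1.2$. By induction,
\[
w(j)=\pm b_j\xi_j+O(\omega b_j),\qquad b_j>0,\qquad1.5\le b_{j+1}/b_j\le1.8 .
\]

Stop at the first $j$ with $b_j\ge w_0$; then $j\le C\log(1/\eta)$. Expanding around the soliton, we find $E(\psi+w)\le\Delta_0-w_0^2/8$. The derivative of $P$ at $S$ in the direction $\ii\,\mathrm{sech}(X/\sqrt2)$ is not zero. So for one of the two signs, $P(\psi+w)\ge\pi+cw_0$, and $\psi+w\in\cW_{n+1}(w_0^2/10)$. Take this sign, and set the control to zero after time $j$. As in Step 2, the path stays in a well and converges to $\cK_{n+1}$. It satisfies \eqref{linger} with $j$ in place of $T_2-T_1$, which proves \eqref{good}.

\subsubsection*{Step 4: monotonicity}

Let $v_n^\pm(q)$ be the value of $V(n,n\pm1)$ on the ring whose length is given by $2\pi n/L=k_c+\eps q$. We show that, for $|q|\le2q_0$ and small $s>0$,
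\begin{equation}\label{semi}
v_n^\pm(q+s)+v_n^\pm(q-s)-2v_n^\pm(q)\le Cs^2\log(1/s).
\end{equation}

Rescale the ring of length $L/(1+\eps s)$ to length $L$. This replaces $\sK(k)$ by $\sK_s(k)=\sK((1+\eps s)k)$, and divides the action by $1+\eps s$. We use the subscript $s$ for the objects of the rescaled system. The roll of wave number $k=k_c+\eps p$ is now given by \eqref{rolls} with parameter $p'=p+sk$.

Let $m_s(p)$ equal $\rho(p')/\rho(p)$ for $|p|\le0.8$ and $1$ for $|p|\ge1$. Let $\mathcal R_s$ extend $Z_{p'}-Z_p$ in the way that $\mathcal R$ extends $Z_p$. Choose both smooth in $s$, with $m_0=1$ and $\mathcal R_0=0$. For $\psi=\sB z$, define
\[
\Psi_sz=(1-\Pi)z+(\chi m_s\,\be_s\otimes\be^*)(|D|)\,z+\eps^2\mathcal R_s\big(e^{\ii k_cx}\psi^\flat,e^{\ii k_cx}\psi^\flat_X\big).
\]
Then $\Psi_0$ is the identity, and $\Psi_s$ maps rolls to rolls.

For $j=1,2$, the expression $\partial_s^j\big(N_s(\Psi_sz)\big)$ therefore vanishes when $z$ is a roll. In its linear part, the symbol $\partial_s^j(\eps^{-2}m_s\mu_s\be_s)$ is $O(1+p^2)$, and the symbol $\partial_s^j(\eps^{-2}\sA_s)$, which acts on $(1-\Pi)z$, is $O(\eps^{-1})$. The remaining terms are Lipschitz for $\|\cdot\|_Y$ on uniformly bounded fields. Subtract the best roll at each $Y$, integrate over $Y$, and use the first bound in \eqref{slave}. This gives
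\[
\big\|\partial_s^j\big(N_s(\Psi_sz)\big)\big\|\le C(\cD+\|N\|).
\]
Also $\|\partial_s^j\partial_T\Psi_sz\|\le C\|z_T\|$.

Apply $\Psi_s$ to the connection of Step 3. The new control satisfies $\|\partial_s^jF_s\|^2\le C\fd$ for $j\le2$. In the original units, $u_s$, $h_s$, $f_s$ and their $s$-derivatives are uniformly $O(\eps)$. Since $\cL/f^2$ is smooth, the new action satisfies $|I''(s)|\le C\log(1/\eta)$. The new path joins the required circles on the ring with parameter $q+2\pi ns/L$. Taking $\eta=s^2$, we obtain \eqref{semi}.

For $s$ of either sign, let $\mathsf D_s=(v_n^\pm(q+s)-v_n^\pm(q))/|s|$. By \eqref{semi}, $\mathsf D_s\ge\mathsf D_{2s}-C|s|\log(1/|s|)$. Fix a small $s_1$, independent of $\eps$, and double $s$ until $|s|\in(s_1/2,s_1]$. The losses add up to at most $Cs_1\log(1/s_1)$, and at the last scale we use \eqref{lead}. Thus
\[
\mathsf D_s\ge\mathrm{sign}(s)\,\Delta_\pm'(q)-Cs_1\log(1/s_1)-o(1)/s_1\qquad\text{for }|q|\le q_0,\ 0<|s|\le s_1 .
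\]
Recall that $\Delta_\pm'(0)=\pm\pi$. Using both signs of $s$, we conclude that the difference quotients of $\pm v_n^\pm$ on $[-q_0,q_0]$ lie in $[2,4]$.

\subsubsection*{Step 5: the thermodynamic limit}

Now $\eps$ is fixed, and constants may depend on it. Fix $q$ and a small $\eta$. We show that
\begin{equation}\label{cauchy}
v_{n'}^+(q)\le v_n^+(q)+C\eta\qquad\text{for all large }n\text{ and }n' .
\end{equation}
The argument for $v^-$ is the same. It follows that $v_n^\pm$ converges pointwise, and uniformly by Step 4. With \eqref{lead}, this proves the theorem.

\emph{Quiet times.} Take the connection \eqref{good} on the ring with $n$ stripes. Let $\eta'$ be much smaller than $\eta$. For $S\ge1$, let $B=B(S)\ge S$ be a large length, fixed below, and put $B_1=B/\eta'$. By the pigeonhole principle there is $S\ge C\log(1/\eta)$, bounded independently of $n$, with
\[
\int_{S\le|T|\le2S+B_1^2}\fd\,dT\le\eta' .
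\]
Every unit subinterval of these two time intervals contains a time with $\fd\le\eta'$. At such a time $|a|$ is uniformly close to $r$, because $\cD$ is small and $G$ is bounded. Within a unit time, $a$ moves by at most $C\eta'^{1/4}$ in the uniform norm. So on both intervals $a=|a|e^{\ii\theta}$, with $|a|$ close to $r$ and
\[
\|\theta_X\|\le C,\qquad\|\theta_{XX}\|^2+\|\theta_T\|^2\le C\fd .
\]
The values of $P$ show that $\theta$ has winding number $0$ on the negative interval and $1$ on the positive one.

Split $\theta_X$ at the frequency $1/B_1$. The low part is uniformly bounded by $CB_1^{-1/2}$. The squared norm of the high part is at most $B_1^2\|\theta_{XX}\|^2$, hence at most $C\eta'$ at some time of each interval. Its time derivative is bounded by $2\|\theta_{XX}\|\|\theta_T\|$. Therefore, throughout both intervals,
\begin{equation}\label{local}
\int_{J'}\theta_X^2\le C\eta'\qquad\text{for every arc }J'\text{ of length }10B .
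\end{equation}
Choose times $T_\pm$ with $\pm T_\pm\in[S,2S]$ and $\fd(T_\pm)\le\eta'/S$. Let $\theta^\pm$ be the phases at these times, mollified at scale one. By \eqref{slave},
\[
\|z(T_\pm)-\cU\psi[\theta^\pm]\|^2+\|\theta^\pm_{XX}\|_{H^2}^2\le C\eta'/S .
\]

\emph{Quiet places.} Put $y(T)=z(T)-z(T_-)$ and $y^*(X)=\sup_{T_-\le T\le T_+}|y(T,X)|$. Then $\|y^*\|^2\le CS\log(1/\eta)$. If $B$ is large enough, every arc of length $B$ contains a point $Y$ with $\|y^*\|_Y^2\le\eta'/S$. Cut the ring at such points into arcs of length between $B$ and $3B$. Near each cut, $\theta^+-\theta^-$ is within $C\sqrt{\eta'/S}$ of a multiple of $2\pi$. The increments of these multiples add up to $2\pi$. So some arc $J$ has increment $2\pi d$, with $d\ge1$.

\emph{Transplanting.} On the ring with $n'$ stripes, let $\tilde\theta^-$ be a periodic phase that agrees with $\theta^-$ within distance $B$ of $J$. We cut off its derivative over a further length $B$, and compensate the total increment slowly along the rest of the ring. Let $\tilde\theta^+$ agree, modulo $2\pi$, with $\theta^+$ on $J$ and with $\tilde\theta^-$ off $J$, interpolating near the two cuts. Its winding number is $d$. By \eqref{local}, for large $n'$,
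\[
\|\tilde\theta^\pm_X\|^2\le C\eta',\qquad\|\tilde\theta^\pm_{XX}\|_{H^2}^2\le C\eta'/S .
\]
For $T_-\le T\le T_+$, define the regular path
\[
\tilde z(T)=\cU\psi[\tilde\theta^-]+\mathbf 1_J\,y(T).
\]
At time $T_-$, the squared norms of $N(z)$, of $N(\tilde z)$, and of $z-\tilde z$ near $J$ are all at most $C\eta'/S$. All kernels decay rapidly, and $y$ is small at the cuts. So, for large $B$,
\[
\|N(\tilde z)-\mathbf 1_JN(z)\|^2\le C\eta'/S\ \text{ on }[T_-,T_+],\qquad\|\tilde z(T_+)-\cU\psi[\tilde\theta^+]\|^2\le C\eta'/S .
\]
Hence the control of $\tilde z$ differs from $\mathbf 1_JF$ by $O(\sqrt{\eta'})$ in the space-time $L^2$ norm. The same is true, on $J$, of $\tilde z-z$ and of $\sK\tilde z-\sK z$. So the action of $\tilde z$ is at most $I+C\sqrt{\eta'}$.

By \eqref{lift} and \eqref{heat}, the lifted heat flow, run backwards, joins $\cK_{n'}$ to $\tilde z(T_-)$ with action $C\eta'$. A straight segment followed by the lifted heat flow joins $\tilde z(T_+)$ to $\cK_{n'+d}$ with action $C\eta'$. Thus $V(n',n'+d)\le v_n^+(q)+C\eta$. By \eqref{lead} and \eqref{only}, $d=1$. This proves \eqref{cauchy}. \qed

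\subsection{Proof of Theorem \ref{main}}

Let $q_2$ be given by Lemma \ref{stable}(b) with $\eta=\frac{c_*}8(\fe(1/2)-\fe(q_0))$, and fix $q_1\in(q_2,1/\sqrt3)$. Let $W$ be as in Lemma \ref{FW}. We must locate the components with $W_i=0$.

\subsubsection*{Step 1: the interior of the band}

We prove that every stable component with $\Phi_i\le\ell\fe(q_2)$ satisfies
\begin{equation}\label{grow}
W_i\ge\tfrac14c_*\big(\Phi_i-\ell\fe(2q_0/3)\big).
\end{equation}
We argue by induction on the value of $\Phi_i$, and may assume that the right-hand side is positive. By Lemma \ref{stable}(a), the component is a circle $\cK_n$ with $|q_n|\ge q_0/2$. By the same lemma, every stable $\cK_j$ with $|\Phi_j-\Phi_n|\le C$ is a circle with $|q_j|=|q_n|+o(1)$. Put $c'=\min(c_1,q_0)$. By \eqref{step}, the interval $(\Phi_n-c',\Phi_n]$ contains the value of $\Phi$ on at most one stable component besides $\cK_n$; that one would lie on the opposite side of the band.

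Take the connection of Lemma \ref{trial} on the side where $\Delta_\pm=\uD$, and continue it at zero cost to a stable component $\cK_j$. We claim that $\Phi_j\le\Phi_n-c'$. Suppose not. Since $\Phi_j\le\cE(z^\circ)$, the component $\cK_j$ is a circle with $\uD(q_j)=\uD(q_n)+o(1)$. It is not the lower neighbour of $\cK_n$, so $\sB z^\circ$ lies outside its wells. Apply \eqref{cross} to the free evolution of $z^\circ$ if this ends in $\cK_j$, and \eqref{barrier} to the continuation otherwise. In both cases $\Phi_j+\uD(q_j)\le\cE(z^\circ)+o(1)$. Thus $\Phi_j\le\Phi_n-2c_1+o(1)$, a contradiction.

Now use \eqref{balance} with $\mathcal I=\{i:\Phi_i<\Phi_n-c'/2\}$. There are $i\in\mathcal I$ and $j\notin\mathcal I$ with
\[
W_i+\uV(i,j)\le W_n+\uD(q_n)+o(1).
\]
At most one of the two can be the exceptional component above, so
\[
d:=\Phi_j-\Phi_i\ge\tfrac12(\Phi_n-\Phi_i)\ge c'/4 .
\]
If $d\ge4/c_*$, then \eqref{crude} gives $\uV(i,j)\ge2+c_*d/2$. Otherwise \eqref{barrier} gives $\uV(i,j)\ge d+\uD(q_n)-o(1)$. In both cases $W_n\ge W_i+\frac14c_*(\Phi_n-\Phi_i)$. This closes the induction.

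\subsubsection*{Step 2: the edge of the band}

Take $\mathcal I=\{i:\Phi_i\le\ell\fe(q_2)\}$, and let $\cK_j$ be any stable component outside it. By \eqref{grow} and \eqref{crude}, the left-hand side of \eqref{balance} is at least $\frac14c_*\ell(\fe(q_2)-\fe(2q_0/3))\ge2\eta\ell$. By Lemma \ref{stable}(b), the right-hand side is at most $W_j+\eta\ell$. So $W_j\ge\eta\ell$. Together with \eqref{grow}, this gives
\begin{equation}\label{outer}
W_i\ge c\ell\quad\text{for every stable component except the circles with }|q_n|\le q_0 .
\end{equation}

\subsubsection*{Step 3: the centre of the band}

By \eqref{outer}, a component with $W=0$ is a circle $\cK_n$ with $|q_n|\le q_0$. Let $\mathcal I$ consist of all stable components except the circles $\cK_{n'}$ with $n'\ge n$ and $q_{n'}\le2q_0$. By \eqref{balance} and \eqref{lead}, there are $i\in\mathcal I$ and $j\notin\mathcal I$ with
\[
W_i+\uV(i,j)\le V(n,n-1)\le\Delta_0+7q_0 .
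\]
By \eqref{outer}, $\cK_i$ is a circle with $|q_i|\le q_0$. By \eqref{only}, $(i,j)=(n-1,n)$. Hence $V(n-1,n)\le V(n,n-1)$. In the same way, $V(n+1,n)\le V(n,n+1)$.

By Theorem \ref{costs}, these two inequalities force $v_+(q_n)-v_-(q_n)\to0$ as $L\to\infty$, uniformly over such $n$. Since $v_+-v_-$ has slope at least $4$, we get $q_n\to q_*$. \qed

\subsection{Proof of Corollary \ref{cor}}

For fixed $L$ and $\gamma$, the law of $u_\gamma$ converges to $\pi_{L,\gamma}$, which is invariant under lattice translations. So every limit as $\gamma\to0$ is invariant under all translations. By Theorem \ref{main}, it is a mixture of uniform measures on circles with wave number within $r_L$ of $k_*$. Finally, $U_k\to U_{k_*}$ locally uniformly as $k\to k_*$. \qed

\subsection{Proof of Theorem \ref{band}}\label{sband}

\emph{(i)} We have $\det\sA(k)=(1-\beta_2\hat\phi_2)(1-\beta_1\Gamma)$, where
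\[
\Gamma=\hat\phi_1-\frac{\lambda^2\beta_2\hat\phi_1^2}{1-\beta_2\hat\phi_2}=y-\lambda^2\sum_{j\ge0}\beta_2^{j+1}y^{2+j\tau_2/\tau_1},\qquad y=\hat\phi_1(k).
\]
As a function of $y$, this has negative second derivative. Its slope is $1$ at $y=0$, and less than $1-\varrho^2\tau_2/\tau_1\le0$ at $y=1$. So $\Gamma$ has a unique maximum on $k\ge0$, which is nondegenerate and attained at some $k_c>0$.

Put $\beta_c=1/\Gamma(k_c)$. Then $1<\beta_c<(1-\lambda\varrho)^{-1}<2-\beta_2$, so the trace of $\sA(k)$ is negative for all $k$. The assertions follow, with $b=\beta_c^2|\Gamma''(k_c)|/2$.

\emph{(ii)} The null vector of $\sA(k_c)$ is proportional to $(1,-t)$, with $0<t\le\varrho\le\beta_2/4$. So $\be\cdot\sQ\be>0$ and $\be\cdot\sQ\be^3>0$, and we can normalize $\be^*\cdot\be^3=\alpha$.

Insert \eqref{rolls}, with $Z_q$ even and $2\pi$-periodic, into $N(z)=0$. The equations for $(\rho,Z_q)$ are smooth in $(\eps,q)$ up to $\eps=0$, in every Sobolev space. On the complement of the critical mode, $\sA$ is invertible. At $\eps=0$, the critical component reads $\rho(1-q^2)=\rho^3$, and the root $\sqrt{1-q^2}$ is simple. The implicit function theorem gives \eqref{rolls}.

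\emph{(iii)} Join a roll to a nearby initial datum by a straight segment, and continue with the free evolution. This is a connection of small action. By \eqref{barrier}, it must end in $\cK_n$. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lyap}]
We use the original units. Let $a_1^2=\int\cN_1\,\phi_1\cN_1$ and $a_2^2=\int\cN_2^2$. Along \eqref{hydro},
\[
\dot\Phi\le-a_1^2+2\lambda a_1a_2+a_2^2,\qquad\frac d{dt}\,\frac{a_2^2}{1-\beta_2}\le-2a_2^2+2\varrho a_1a_2 .
\]
Since $\lambda+\varrho\le1/2$, we get $\dot\cE_0\le-\frac12(a_1^2+a_2^2)$. A control adds the term $\int p\cdot f$, where $p=\nabla\cE_0$ is bounded and $\int|p|^2\le C(a_1^2+a_2^2)$. The inequality follows from $pf\le s^{-1}\cL+Csp^2$, with $s$ small.

Let $u$ be steady, so that $\sA u=g:=h-\tanh h$. With $\mathsf R=(1-\beta_2\phi_2)^{-1}$, elimination of $u_2$ gives
\[
(1-\beta_1\Gamma(D))u_1+g_1+\beta_1\lambda\phi_1\mathsf Rg_2=0 .
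\]
We have $u_1g_1\ge u_1^4/3$, $|g_2|\le|h_2|^3/3$ and $|h_2|\le\beta_2\lambda\mathsf R|\phi_1u_1|$. Multiply the equation by $\omega^2u_1$, where $\omega=e^{-\eps|x-x_0|}$, and integrate over $\R$. By \eqref{hyp} and H\"older's inequality, the nonlinear terms contribute at least $\frac14\int\omega^2u_1^4$. The kernel of $\Gamma(D)$ is even and decays exponentially, so moving one factor $\omega$ across it costs $O(\eps^2)\int\omega^2u_1^2$. Hence
\[
\int\big(\eps^2+\min\{(|k|-k_c)^2,1\}\big)|\widehat{\omega u_1}|^2dk\le C\int\omega^2\big(C\eps^2u_1^2-\tfrac14u_1^4\big)\le C\eps^3 .
\]
By Cauchy--Schwarz, $|\phi_1(\omega u_1)|\le C\eps$. Also $|\phi_1((1-\omega)u_1)(x_0)|\le C\eps$. So $\phi_1u_1$ is uniformly $O(\eps)$, and then so are $h_2$, $u_2$, $h_1$ and $u_1$.

On continuous functions, $\cN$ is analytic and equals minus the identity plus a compact map. Its zero set is compact and, by the Lyapunov--Schmidt reduction, locally a finite-dimensional real analytic set. Such sets are locally connected by piecewise $C^1$ arcs \cite{BM88}. Along these arcs $\Phi$ is constant, and a slow motion has arbitrarily small action.
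\end{proof}

\begin{proof}[Proof of Lemma \ref{red}]
A multiplier is bounded for $\|\cdot\|_Y$ if its symbol and four derivatives in the variable $k/\eps$ are bounded. Taylor expansion of the symbols gives, with errors in $\|\cdot\|_Y$,
\begin{gather}
\frac{\sB\sA z}{\alpha\eps^2}=\psi+\psi_{XX}+O(\delta\|\psi\|_{2,Y})\quad\text{for }\psi=\sB z,\label{lin}\\
\sK\sJ\psi=2\,\mathrm{Re}(e^{\ii k_cx}\psi)\,\be+O(\eps^{1-}\|\psi\|_{1,Y}),\qquad
\sB(e^{\ii jk_cx}\psi\,\be^3)=\alpha\mathbf 1_{j=1}\psi+O(\eps^{1-}\|\psi\|_{1,Y}),\notag
\end{gather}
where $j\in\{\pm1,\pm3\}$. If $\psi$ is bounded in $H^1_{\rm ul}$, the error in the second formula is also $o(1)$ in the uniform norm. Expanding the cube, we get \eqref{cubic}.

The expressions on the left-hand sides of \eqref{lift} vanish at plane waves. Subtract their value at a plane wave $\psi'$. By \eqref{lin} and \eqref{cubic}, their weighted norms are at most $C\|\psi-\psi'\|_{2,Y}$ and $o(1)\|\psi-\psi'\|_{2,Y}$, respectively. Minimize over $\psi'$, square, and integrate over $Y$.

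For \eqref{slave}, the field $v=z-\cU\psi$ lies in the range of $1-\Pi$, so $\|\sA v\|\ge c\delta^2\|v\|$. Since $N(z)-N(\cU\psi)=\sA v/(\alpha\eps^2)+O(\|v\|)$, the first bound follows from \eqref{lift}. The second then follows by subtracting a roll, as above.

Finally, $c_0\sQ\sK(k)\be(k)=(1+O(\delta))\,\be^*(k)/|\be^*|^2$ on the support of $\tilde\chi$, and $\|(1-\chi)w\|=o(1)\|w\|_{H^1}$. This gives \eqref{pair}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tame}]
Let $H_0$ be large. Let $T_0\le\infty$ be the first time at which $\|\sK z\|_\infty=H_0$. By Lemma \ref{lyap}, $T_0>-\infty$. We work on $(-\infty,T_0)$, at first in the original units and with space-time norms.

Split $f=f'+f''$ componentwise, where $f''=f\,\mathbf 1\{|f|>\eps^{5/4}\}$. The part $f''$ contributes at least $c\eps^{5/4}\|f''\|_1$ to the action. So $\|f'\|_2\le C\eps^{3/2}$ and $\|f''\|_1\le C\eps^{7/4}$. Let
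\[
g(t)=\int_{-\infty}^te^{-(t-s)}f''(s)\,ds,\qquad\tilde u=u-g .
\]
Then $\|g\|_1+\|\sK g\|_2+\|\sK g\|_\infty\le C\|f''\|_1$. Since $\partial_t\tilde u=-\tilde u+\tanh h+f'$, we have $|\tilde u|\le CH_0\eps$. The new control $\tilde f=f'+\tanh h-\tanh\tilde h$ is $O(\eps^{5/4})$. Pointwise,
\[
\cL(\tilde u,\tilde h,\tilde f)\le\cL(u,h,f')+C\eps^{5/2}|g|+C(|f'|+|\sK g|)|\sK g| .
\]
This follows from smoothness where $|u|\le1/2$, and from $|g|\ge1/4$ elsewhere. The last two terms have integral at most $C\eps^{3/2}\|f''\|_1$, which is less than the action saved. So the action does not increase, and $\sK z$ changes by $O(\eps^{3/4})$.

We now drop the tildes. Duhamel's formula gives $\|\sK(1-\Pi)z\|_\infty\le\eps^{1/2-}$. The envelope is bounded by $CH_0$ and, by \eqref{lin}, solves a perturbed heat equation. The weighted energy estimate gives, for all $T$ and $Y$,
\begin{equation}\label{H2}
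\|\psi(T)\|_{1,Y}^2+\int_{T-1}^T\|\psi\|_{2,Y}^2\le C(H_0).
\end{equation}
By \eqref{lin} and \eqref{cubic}, $\psi_T=-\nabla E(\psi)+R$, where $\int_{T-1}^T\|R\|_Y^2\le CM+o(1)$.

The bounded solution of $\zeta_T=\zeta_{XX}-\zeta+R$ has a uniform bound that does not depend on $H_0$. The maximum principle for $|\psi-\zeta|^2$, with the cubic damping, gives such a bound for $\psi$, and therefore for $\sK z$. So $T_0=\infty$ if $H_0$ is large. The same argument shows that the fields along every tame connection are moderate.

Finally, $\partial_t\cN=-(\cN+f)+\cosh^{-2}(h)\,\sK(\cN+f)$. Both $f$ and, by Lemma \ref{lyap}, $\sK\cN$ are square integrable in space-time. So $\cN\to0$ in $L^2$ at both ends, and $u=\tanh h-\cN$ approaches the end components in $L^2$. Short straight segments then turn the connection into a regular path of finite duration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{GL}]
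(a) We may assume $G\le\Delta_0$, so that $\max|a|\ge r-o(1)$. Suppose that $a=se^{\ii\theta}$ does not vanish, and write $\min(r,\min s)=s_0=r\cos\vartheta$. Modulo $2\pi r^2$, the momentum equals $P_0=\int(s^2-r^2)\theta_X$. Completing the square in $\theta_X$,
\[
G-\frac{s_0}{\sqrt2}|P_0|\ge\int\frac{s_X^2}2+\frac{(r^2-s^2)^2}4\Big(1-\frac{s_0^2}{s^2}\Big)\ge\sqrt2\int_{s_0}^r(r^2-s^2)\sqrt{1-\frac{s_0^2}{s^2}}\,ds-o(1).
\]
The last integral term equals $\mathcal G(p)-s_0p/\sqrt2$ at $p=r^2(2\vartheta-\sin2\vartheta)$, as one sees by differentiating in $s_0$. So $G+o(1)$ is at least the value at $|P_0|$ of the tangent line to $\mathcal G$ at $p$. On $[0,\infty)$ this line lies above $\mathcal G$. If $a$ vanishes, the same computation with $s_0=0$ gives $G\ge\max\mathcal G-o(1)$.

(b) If $G$ is bounded, then $\|a_{XX}\|\le C(1+\|\nabla E\|)$. Comparing $a$ near $Y$ with the constant $re^{\ii\arg a(Y)}$ gives the first bound.

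If $\psi=se^{\ii\varphi}$ is flat, the two components of $-e^{-\ii\varphi}\nabla E$ are
\[
R_1=s_{XX}+s(1-s^2-\varphi_X^2),\qquad R_2=s\varphi_{XX}+2\varphi_Xs_X .
\]
Test $R_1$ against $s_{XX}$, integrate by parts, and eliminate $\varphi_{XX}$ with $R_2$. The leading terms are $\|s_{XX}\|^2+2(1-3q^2)\|s_X\|^2$. Hence
\[
\|s_X\|_{H^1}+\|\varphi_{XX}\|+\big\|s-\sqrt{1-\varphi_X^2}\,\big\|\le C\|\nabla E\| .
\]
Comparison with the tangent plane wave at each $Y$ gives $\cD\le C\|\nabla E\|$. This argument does not need $q$ to be one of the $q_n$.

In a well, it remains to show that $\psi$ is flat when $\|\nabla E\|$ is small. Otherwise a local limit is a nonconstant solution of $a_{XX}+2\ii qa_X+(r^2-|a|^2)a=0$ on $\R$ with finite $G$. By \cite[Theorem 1]{BGS08}, every such solution is, up to translations and rotations,
\begin{equation}\label{soliton}
S_q=\sqrt{1-3q^2}\,\tanh\Big(X\sqrt{(1-3q^2)/2}\Big)-\ii\sqrt2\,q,
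\end{equation}
and $G(S_q)=\mathcal G(p_\pm)$. As $p_-<P<p_+$, this gives $\liminf E\ge\uD$, a contradiction.

(c) A tangent line to $\mathcal G$ with positive slope exceeds $\max\mathcal G$ on $[\pi r^2,\infty)$. So the proof of (a) gives $\min|a|\to0$. Centre $a$ at its minimum. A weak local limit has a zero and satisfies $G\le\Delta_0$. Equality then holds in the bound of (a). Thus the limit has modulus $|\tanh(X/\sqrt2)|$ and a constant phase on each half-line, the convergence is strong, and no energy escapes. Modulo $2\pi$, the momentum converges to minus the jump of the phase. So the jump is $\pi$.

(d) If $\psi$ is not flat, a local limit is $S_0$, and $P\to\pi$ modulo $2\pi$ as in (c). If it is flat, the proof of (a) gives $|P_0|\le\sqrt2G/s_0<3/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sharp}]
\emph{The functional.} We take $\cE=\Phi+\frac12\alpha\eps^2\langle N,\sS N\rangle$, where $\sS$ is a bounded symmetric multiplier. At moderate fields,
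\[
\nabla\cE=\sP N+O(\eps^2\|N\|),\qquad\sP=-c_0\sQ\sK+\sA^T\sS .
\]
Let $\kappa'>0$ be small compared with $\kappa$. We look for $\sS$ such that, at the threshold,
\begin{equation}\label{LMI}
y\cdot\sP(k)y+(1-\kappa')|\sP(k)y|^2\le-c|y|^2\qquad\text{for all }k\text{ and all }y\in\R^2 .
\end{equation}
The strict inequality is convex in $\sS$ and open in $k\in[0,\infty]$. By a partition of unity, it suffices to solve it for each $k$.

For $k\ne k_c$, let $\sS_1$ solve $\sA^T\sS_1+\sS_1\sA=-1$, and take $\sS=c_0\sQ\sA^{-1}\sK+t\sS_1$. Then $\sP=t\sA^T\sS_1$, which satisfies \eqref{LMI} for small $t>0$. For $k=k_c$, let $\mathbf f,\mathbf f^*$ be the eigenvectors of the negative eigenvalue. A suitable multiple of $\mathbf f^*\otimes\mathbf f^*$ gives
\[
-\sP=\be^*\otimes\be^*/|\be^*|^2+t\,\mathbf f^*\otimes\mathbf f^* .
\]
This is positive definite with norm at most $1+Ct$, so again \eqref{LMI} holds for small $t$. The differential inequality follows from \eqref{LMI} and $\langle p,F\rangle\le(1-\kappa')\|p\|^2+\|F\|^2/(4-4\kappa')$.

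\emph{A reference field.} As $G$ is bounded, boundedly many unit intervals cover the set $\{|a|\le r/2\}$. A change of $a$ that is bounded in $H^1$ removes this set. The winding number is then bounded, because $P$ is, and another such change makes it zero. After smoothing the phase, we obtain a periodic $\theta$ as in \eqref{heat}, such that $\psi_0=\psi[\theta]$ satisfies $\|\psi-\psi_0\|_{H^1}\le C$.

By \eqref{lift} and \eqref{pair}, along any curve of envelopes that is bounded in $H^1_{\rm ul}$,
\begin{equation}\label{integrate}
\frac d{ds}\Phi(\cU\psi_s)=\frac d{ds}E(\psi_s)+o(1)\,\cD(\psi_s)\,\|\partial_s\psi_s\|_{H^1}.
\end{equation}
With \eqref{heat}, this shows that $z_0=\cU\psi_0$ satisfies $\Phi(z_0)=\Phi_n+E(\psi_0)+o(1)$. Also $\|N(z_0)\|\le C$.

\emph{Expansion.} Write $y=z-z_0=\sJ w+v$, with $w=\sB y$ and $v=(1-\Pi)y$. By \eqref{lift}, $w=\psi-\psi_0+o(1)$ in $H^1$. We have $N(z)=\sA y/(\alpha\eps^2)+O(1+\|v\|)$ and $\|\sA y\|\le o(1)+C\|v\|$. Integrate $\nabla\Phi$ along the segment from $z_0$ to $z$, using \eqref{cubic}, \eqref{lift} and \eqref{pair}. With the symmetric multiplier $\mathsf M=\sP\sA$, we get
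\[
\cE(z)-\Phi(z_0)=E(\psi)-E(\psi_0)+\frac{\langle y,\mathsf My\rangle}{2\alpha\eps^2}-\frac{\|w_X\|^2-\|w\|^2}2+o(1)+O(\|v\|+\|v\|^2).
\]
By \eqref{LMI}, $\sA^T\mathsf M+\mathsf M\sA\le-c\sA^T\sA$. So $\mathsf M(k)$ is uniformly positive definite for $k$ away from $\pm k_c$. Near $k_c$, a vector $\hat y=y_1\be(k)+y_2\mathbf f(k)$ satisfies
\[
\overline{\hat y}\cdot\mathsf M\hat y\ge\Big(-\frac\mu{|\be^*|^2}-C|\mu|(|k-k_c|+\eps)\Big)|y_1|^2+c|y_2|^2 .
\]
Since $\chi^2+(1-\chi)^2\le1$, and $-\mu\ge c\delta^2$ where $\chi\neq1$, it follows that
\[
\frac{\langle y,\mathsf My\rangle}{2\alpha\eps^2}\ge\frac{\|w_X\|^2-\|w\|^2}2+\eps^{-1}\|v\|^2-o(1).
\]
The term $\eps^{-1}\|v\|^2$ absorbs $O(\|v\|+\|v\|^2)$ up to $o(1)$.
\end{proof}

The next two proofs use a known instability result \cite{KZ85}. We include the short argument.

\begin{lemma}\label{unst}
Let $\psi$ be a bounded solution of $\nabla E(\psi)=0$ on $\R$ whose second variation is nonnegative on $C_c^\infty$. Then $\psi$ is a plane wave with $|p|\le1/\sqrt3$.
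\end{lemma}
\begin{proof}
A nonnegative Schr\"odinger operator on $\R$ has no nontrivial bounded null function with a zero. Indeed, its restriction to a half-line would be a minimizer that does not solve the equation.

The current $\mathrm{Im}(\bar\psi\psi_X)$ is constant. If it vanishes, we may take $\psi$ real. The second variation in imaginary directions is $-\partial^2-1+\psi^2$, and it annihilates $\psi$. So $\psi$ has no zero, and $\psi\equiv\pm1$.

Otherwise $\psi=se^{\ii\varphi}$ with $s$ bounded away from zero. The second variation in the direction $(\tilde s,\tilde\varphi)$ is
\[
\int\tilde s_X^2+(3s^2-1-3\varphi_X^2)\tilde s^2+(s\tilde\varphi_X+2\varphi_X\tilde s)^2 .
\]
The last term can be made arbitrarily small by the choice of $\tilde\varphi$. The remaining operator annihilates $s_X$. The equation for $s$ has at most two equilibria, and so no heteroclinic orbit; hence $s_X$ has a zero. Therefore $s$ is constant, and $2-6\varphi_X^2\ge0$.
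\end{proof}

\begin{proof}[Proof of Lemma \ref{trial}]
The Hessian of $E$ at the soliton \eqref{soliton} has essential spectrum in $[0,\infty)$. By Lemma \ref{unst}, its lowest eigenvalue $-\omega$ is negative, uniformly for $|q|\le q_1$. Let $\xi$ be a normalized eigenfunction. The unstable manifold theorem gives two trajectories of the gradient flow,
\[
S_q\pm e^{\omega T}\xi+O(e^{2\omega T}),\qquad T\le T^\circ .
\]
Their energy is below that of $S_q$ by about $\frac12\omega e^{2\omega T}$.

To move them to the ring, cut them off at a large distance $B$. Then let the phase turn slowly over a further length $B$, so that $S_q$ has momentum close to $p_\pm$. On bounded time intervals, all errors vanish as $B\to\infty$. By Lemma \ref{GL}(a), $E\ge\Delta_\pm-C(P-p_\pm)^2-o(1)$. So the derivative of $P$ in the direction $\xi$ is not zero, and the two trajectories lie on opposite sides of $p_\pm$. We fix $T^\circ$ and $c_1$ so that both end at energy at most $\Delta_\pm-3c_1$.

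The inner endpoint lies in $\cW_n(c_1)$. By Lemma \ref{GL}(b), its gradient flow converges to the plane waves of wave number $q$. Run this flow and the inner trajectory backwards, cross to the outer trajectory very near $S_q$, and follow it up to time $T^\circ$. For any $\eta>0$, this gives a uniformly smooth path with
\[
\frac14\int\|\psi_T+\nabla E\|^2\le\Delta_\pm+\eta,\qquad\int\big(\cD^2+\|\psi_T\|_{H^1}^2\big)\le C(\eta).
\]
By \eqref{lift}, the control $F$ of $\cU\psi$ is bounded in the space-time $L^2$ norm, and $\sB F=\chi(\psi_T+\nabla E)+o(1)$ in that norm.

It remains to turn $F$ in the cheapest direction. Let $\mathsf O$ be the multiplier with symbol $\chi\,\be^*\otimes\be^*/|\be^*|^2$, evaluated at $|k|$. Let $y$ solve
\[
y_T=\frac{\sA y}{\alpha\eps^2}+(\mathsf O-1)F,\qquad y(-\infty)=0 .
\]
The forcing has no critical component for $||k|-k_c|\le\delta$. So $y=O(\eps^{2-})$ uniformly, in $L^2$ at each time, and in the space-time $L^2$ norm. The path $\cU\psi+y$ is tame and has control $\mathsf OF+O(\|y\|)$. Since $\|\mathsf OF\|=(1+o(1))\|\sB F\|$, its action is at most $\Delta_\pm+\eta+o(1)$. Let $z^\circ$ be its endpoint, and continue with zero control. The value of $\cE(z^\circ)$ is given by \eqref{integrate}.
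\end{proof}

\begin{proof}[Proof of Lemma \ref{stable}]
Let $z$ be steady. Its envelope is bounded in $H^2_{\rm ul}$ by \eqref{H2}, and $z=\sJ\psi+O(\eps^{2-})$ uniformly. For $w$ bounded in $H^2_{\rm ul}$, formulas \eqref{lin}, \eqref{cubic} and \eqref{pair} give $\|N(z+\sJ w)\|\le C\|w\|_{H^2}$ and
\begin{equation}\label{second}
\cE_0(z+\sJ w)-\Phi(z)=E(\psi+w)-E(\psi)-\langle\nabla E(\psi),w\rangle+o(1)\|w\|_{H^2}^2 .
\end{equation}

(a) Every local limit of translates of $\psi$ is a bounded solution of $\nabla E=0$. Suppose its second variation is negative at some $w$. By \eqref{second}, $\cE_0(z+s\sJ w)<\Phi(z)$ for all small $s\neq0$. The free evolution then leads to a lower component, so $z$ is not in a stable one. By Lemma \ref{unst}, a stable state is therefore $C^1$-close, near each $Y$, to a plane wave with $|q(Y)|\le1/\sqrt3$.

We show that $q(Y)$ is nearly constant. Let $\omega(X)$ be periodic, with $\omega'$ the difference of two translates of a fixed bump function. Multiply the equation $\sQ\sA u=\sQ(\mathrm{artanh}\,u-u)$ by $\omega u_x$, and integrate in $x$. After an integration by parts, the right-hand side is $O(\eps^4)$. The left-hand side equals $\int\omega'\,\mathfrak b(u,u)\,dX$, where $\mathfrak b$ is the bilinear operator, bounded on $L^\infty$, with symbol
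\[
\mathfrak b(k,k')=\frac{k'\sQ\sA(k)-k\,\sQ\sA(k')}{2(k-k')} .
\]
For $k=k_c+\eps p$ and $k'=k_c+\eps p'$,
\[
\be(k)\cdot\mathfrak b\,\be(k')=\frac{k'\mu(k)-k\mu(k')}{2(k-k')}\,\be(k)\cdot\sQ\be(k')=-c\,\eps(p+p')+O\big(\eps^2(1+p^2+p'^2)\big).
\]
Terms with frequencies near $\pm2k_c$ are negligible against $\omega'$. It follows that $\int\omega'\,\mathrm{Im}(\bar\psi\psi_X)=o(1)$. So $q(Y)(1-q(Y)^2)$ is constant up to $o(1)$. Since $q(1-q^2)$ is injective on the closed band, the same is true of $q(Y)$.

Integrating $\nabla\Phi(sz)-s\nabla\Phi(z)$ against $z$ over $0\le s\le1$ gives $\Phi=-\frac14\int|\psi|^4+o(\ell)=\ell(\fe(q)+o(1))$. If $|q|\le q_1$, then $\psi$ is flat. By Lemma \ref{GL}(b) and \eqref{slave}, $\cD\le o(1)\cD$. Thus $\psi$ is a plane wave and $z=\cU\psi$ is a roll.

(b) Take $q=\pm1/\sqrt3$, where $\fe''=0$ and $\fe'''\ne0$. Let $\theta=s\,\Theta(pX)$, with $\Theta$ smooth and periodic and $\fe'''(q)\int\Theta'^3<0$. The mean energy of $\psi[\theta]$ exceeds that of $\psi[0]$ by $-cs^3p^3+O(s^2p^4)$. For $p\ll s$ this is a negative number, which we call $-2\varkappa$. The function $g=\psi[\theta]/\psi[0]-1$ is $O(s)$ in $C^2$.

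Let $z$ be a stable state with $\Phi>\ell\fe(q_2)$. Put $w=g\psi$, with the sign of $q$ matching that of the wave number of $\psi$, and with $g$ cut off at one place to fit the ring. The straight segment from $z$ to $z+\sJ w$, run in unit time, has action at most $Cs^2\ell$. This is less than $\eta\ell$ for small $s$. If $q_2$ is close enough to $1/\sqrt3$, then (a) and \eqref{second} give
\[
\cE_0(z+\sJ w)\le\ell\big(\fe(1/\sqrt3)-\varkappa\big)\le\ell\fe(q_2).
\]
The free evolution, followed by a path of zero cost, ends in the required component.
\end{proof}

\begin{proof}[Proof of Lemma \ref{FW}]
We use the original units and follow \cite[Chapter 6]{FW12}. Two standard bounds are needed. Let the initial configurations converge to a point of $\mathcal X$, and fix a time interval. Then $u_\gamma$ satisfies the large deviation upper bound with rate $I$, whose level sets are compact. It also satisfies the lower bound at every regular path.

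For one line this is due to Comets \cite{Com87}. The usual proof \cite[Chapter 10]{KL99} needs no reversibility. For smooth $p$, the exponential martingale of $\gamma^{-1}\int p\cdot du_\gamma$ is the exponential of $\gamma^{-1}$ times
\[
\Big[\int p\cdot u\Big]_0^t-\iint\big(\partial_tp\cdot u+p\cdot\cN(u)+\textstyle\sum_i\mathcal H(u_i,h_i,p_i)\big),
\]
up to an error that vanishes with $\gamma$. This functional is weakly continuous, because $\mathcal H$ is affine in $u$ for given $h$. Its supremum over $p$ is $I$. This gives exponential tightness and the upper bound. A regular path solves the hydrodynamic equation of the process tilted by a bounded $p$. Approximating $p$ by smooth functions, the law of large numbers and the entropy inequality give the lower bound.

Fix $\eta>0$. We can choose small disjoint neighbourhoods $O_i$ of all the components so that:
\begin{enumerate}
\item[(1)] every path from $\bar O_i$ to $\bar O_j$, $j\neq i$, has action at least $\uV(i,j)-\eta$;
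\item[(2)] every point of $\bar O_i\cap\mathcal X$ is joined to $\cK_i$ by a regular path of bounded duration and action at most $\eta$.
\end{enumerate}
For (1), Lemma \ref{lyap} shows that paths of bounded action spend a bounded time outside any neighbourhood of the steady states. As the $O_i$ shrink, such paths therefore break into a finite chain of connections, and $I$ is lower semicontinuous. For (2), a long free evolution turns weak closeness to a steady state into uniform closeness, and we finish with a straight segment.

Observe the process at the multiples of a large time $t_0$. By (2), Lemma \ref{lyap} and the lower bound, two things hold for small $\gamma$. From any configuration, one step leads to the neighbourhood of a stable component with probability at least $e^{-3\eta/\gamma}$. From $O_j$, one step leads to $O_i$ with probability at least $e^{-(V(j,i)+3\eta)/\gamma}$.

By Lemma \ref{lyap}, avoiding all the $O_i$ for many consecutive steps has a large action. So, by (1) and the upper bound, the first neighbourhood visited after a start in $O_i$ is $O_j$, $j\ne i$, with probability at most $e^{-(\uV(i,j)-2\eta)/\gamma}$.

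Let $O$ be the union of the neighbourhoods of the stable components. The expected number of steps before reaching $O$ is at most $e^{3\eta/\gamma}$. Start in $O_i\subset O$, and decompose the trajectory at its last exits from the unstable neighbourhoods. The expected number of visits to $O_j$, $j\neq i$, up to and including the first return to $O$, is then at most $e^{-(\uV(i,j)-C\eta)/\gamma}$. Here $C$ depends on the number of components.

By Lemma \ref{tame}, $\uV(i,j)>0$ when $\cK_i$ is stable. So $\pi_{L,\gamma}(O_j)\to0$ for unstable $\cK_j$, if $\eta$ is small. Every limit of $\pi_{L,\gamma}$ is invariant under \eqref{hydro}, and is therefore carried by the steady states. Finally, the restriction of $\pi_{L,\gamma}$ to $O$ is invariant for the chain of returns to $O$. The flux out of $\mathcal I$ thus equals the flux into $\mathcal I$. With $W_i=-\lim\gamma\log\pi_{L,\gamma}(O_i)$ along a subsequence, this is \eqref{balance} up to $C\eta$. We conclude by letting $\eta\to0$, with nested neighbourhoods and a diagonal subsequence.
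\end{proof}

\end{document}
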